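\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\TMM}{T_{\mathrm{MM}}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\alg}[1]{\textup{\textbf{#1}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Inverse-Free Matrix Pencil Diagonalization with\\ Doubly Logarithmic Overhead and Logarithmic Precision}
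\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Demmel, Dumitriu, and Schneider proved that every $n\times n$ matrix pencil can be diagonalized to backward error $\varepsilon$, without matrix inversion, in $O(\TMM(n)\log^2\frac n\varepsilon)$ exact arithmetic operations, where $\TMM(n)$ is the cost of matrix multiplication. We give a randomized, inverse-free algorithm with the same guarantee that takes
$O\big((\TMM(n)+n^2\log\frac n\varepsilon)\log\log\frac n\varepsilon\big)$
operations and runs in floating-point arithmetic with $O(\log\frac n\varepsilon)$ bits of precision. For inverse polynomial $\varepsilon$, the overhead over one matrix multiplication drops from $\log^2 n$ to $\log\log n$. To our knowledge the result is new even for a single matrix, where the best previous bound at logarithmic precision was $O(n^3\log^2\frac n\varepsilon)$ operations for a Schur form. The algorithm finds each spectral split from determinants of a banded copy of the pencil. It then deflates the converged eigenvalues partway through repeated squaring, so that most squarings act on a small pencil.
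\end{abstract}

{\small
\noindent\textbf{Keywords:} Matrix pencil, diagonalization, divide-and-conquer, floating-point arithmetic\\
\textbf{AMS MSC2020 Codes:} 15A22, 65F15, 65Y20}

\tableofcontents

\section{Introduction}

\subsection{The Generalized Eigenvalue Problem}
An eigenpair of the pencil $(A,B)\in\C^{n\times n}\times\C^{n\times n}$ is a solution of $Av=\lambda Bv$ with $v\ne0$. A general pencil may have defective or infinite eigenvalues, and $\det(A-zB)$ may even vanish identically. A task that makes sense for every input is \emph{approximate diagonalization}: find invertible $S,T$ and diagonal $D$ such that $(SDT^{-1},ST^{-1})$ is within $\varepsilon$ of $(A,B)$. This paper asks how many operations, and how many bits of precision, that task requires.

We call an algorithm \emph{inverse-free} if it never inverts a matrix or solves a linear system, and uses only matrix products, QR factorizations, and scalar arithmetic. Throughout, $n\geq2$, $0<\varepsilon<1$, and
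$$L=\log_2(4n/\varepsilon).$$
We write $\TMM(n)=n^\omega$, where $2<\omega\le3$ is the exponent of a fixed, stable matrix multiplication algorithm.

\subsection{Divide-and-Conquer Eigensolvers}
Spectral divide-and-conquer cuts the spectrum with a line or circle, computes the deflating subspace for each side, and recurs. The subspaces can be found without inversion by the implicit repeated squaring of Malyshev \cite{Mal} and Bai, Demmel, and Gu \cite{BDG}, which Ballard, Demmel, and Dumitriu \cite{BDD} combined with randomized rank-revealing factorizations. Banks, Garza-Vargas, Kulkarni, and Srivastava \cite{BGKS} showed that a small Gaussian perturbation shatters the pseudospectrum of any matrix, after which good cuts exist. Demmel, Dumitriu, and Schneider \cite{DDS} extended shattering to pencils and obtained an inverse-free algorithm that takes $O(\TMM(n)L^2)$ exact operations. They left its floating-point analysis open.

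The two factors of $L$ have different sources. A binary search for a balanced cut tries $O(L)$ lines, and each trial takes $O(L)$ squarings of the full pencil. We deal with them separately.
\begin{enumerate}
\item \textbf{Finding the cut.} A unitary reduction to lower bandwidth $n/L^{O(1)}$ costs as much as $O(\log L)$ matrix multiplications. After it, $|\det(A-zB)|$ is cheap to evaluate, and Jensen's formula converts such values into approximate eigenvalue counts. The search then needs no squaring.
\item \textbf{Making the cut.} We choose a circle with only an $O(1/\log n)$ fraction of the eigenvalues near it. After $O(\log L)$ squarings all other eigenvalues are numerically zero or infinite and can be removed. The remaining squarings act on a pencil so small that their total cost is $O(\TMM(n))$.
\end{enumerate}

\subsection{Matrix Pencil Diagonalization}
Our main result combines Theorem \ref{thm:RPD} and Proposition \ref{prop:cost}. The floating-point model is given in Section \ref{sec:model}.

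\begin{thm}\label{thm:main}
There is a randomized, inverse-free algorithm that, given $\varepsilon\in(0,1)$ and any $A,B\in\C^{n\times n}$ with $\|A\|_2,\|B\|_2\le1$, returns with probability $1-O(1/n)$ invertible $S,T$ and diagonal $D$ satisfying
$$\|A-SDT^{-1}\|_2\le\varepsilon\qquad\text{and}\qquad\|B-ST^{-1}\|_2\le\varepsilon .$$
It runs on a floating-point machine with $O(L)$ bits of precision, and every run takes
$$O\big((\TMM(n)+n^2L)\log L\big)$$
arithmetic operations. This is $O(\TMM(n)\log L)$ whenever $\log(1/\varepsilon)=O(n^{\omega-2})$.
\end{thm}

Singular pencils are allowed, and exact arithmetic is the special case of zero roundoff. The same bounds hold for generalized Schur form, and for the diagonalization and Schur form of a single matrix (Corollary \ref{cor:schur}).

\subsection{Complexity and Numerical Stability}
Table \ref{tab} compares Theorem \ref{thm:main} with the closest earlier results. For all $n$ and $\varepsilon$, the operation count of \cite{DDS} is improved by a factor $\Omega(L/\log L)$. The factor is $\Omega(L^2/\log L)$ unless $\varepsilon$ is exponentially small in a power of $n$.

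\begin{table}[h]
\centering
\begin{tabular}{llll}
\hline
Reference & Input & Operations & Bits\\
\hline
Banks et al.\ \cite{BGKS} & any matrix & $O(\TMM(n)L^2)$ & $O(L^4\log n)$\\
Demmel et al.\ \cite{DDS} & any pencil & $O(\TMM(n)L^2)$ & exact\\
Demmel et al.\ \cite{DDSdef} & definite pencil & $O(\TMM(n)L\log L)$ & exact\\
Sobczyk \cite{Sob} & Hermitian matrix & $O(\TMM(n)\log n)+n^2L^{O(1)}$ & exact\\
Colbrook \cite{Col} & any matrix (Schur form) & $O(n^3L^2)$ & $O(L)$\\
Theorem \ref{thm:main} & any pencil & $O((\TMM(n)+n^2L)\log L)$ & $O(L)$\\
\hline
\end{tabular}
\caption{Cost of reaching backward error $\varepsilon$. The entry for \cite{DDSdef} assumes a Crawford number of at least $(\varepsilon/n)^{O(1)}$. The algorithm of \cite{Sob} is deterministic and the others are randomized.}\label{tab}
\end{table}

Shah \cite{Shah} achieved logarithmic precision in nearly matrix multiplication time for Hermitian matrices. For general matrices, logarithmic precision in nearly cubic time was posed as \cite[Problem 3.3]{Simons}. Colbrook \cite{Col} recently obtained it, using the sign function and classical inversion. He has also derandomized shattering in nearly cubic time in exact arithmetic \cite{Col2}. On the inverse-free side, a floating-point bound for repeated squaring on its own is proved in \cite{DDSproj}, following Malyshev.

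Methods that pass through the characteristic polynomial, such as that of Pan and Chen \cite{PC}, can have lower operation counts when exact arithmetic has unit cost. They rely on linear solves and are not known to work at logarithmic precision (see the discussion in \cite{Sob}), and we claim no improvement on their exact operation counts. Our constants depend on $\omega$, are large, and have not been optimized.

\subsection{Outline}
\begin{enumerate}
\item Section \ref{sec:background} fixes the model and shows that shattering is inherited by approximate subproblems.
\item Section \ref{sec:search} finds a balanced dividing circle from determinants (Theorem \ref{thm:circle}).
\item Section \ref{sec:dnc} computes the deflating subspaces (Theorem \ref{thm:deflate}) and analyzes the recursion (Theorem \ref{thm:EIG}).
\item Section \ref{sec:RPD} assembles the diagonalization and counts operations.
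\end{enumerate}

\section{Background}\label{sec:background}

\subsection{Black-Box Assumptions}\label{sec:model}
From now on $\|\cdot\|$ is the spectral norm, $X^H$ is the conjugate transpose, and $\Lambda(A,B)$ is the spectrum. Norm bounds and distances for pencils apply to each of the two matrices. Arithmetic is binary floating point, in which $+,-,\times,\div,\sqrt{\cdot}$ have relative error at most $\uu$. As in \cite{BGKS,DDS,Col}, overflow and underflow are ignored. We use the black boxes of \cite{BGKS} and \cite[Appendix B]{DDS}, omitting inversion.

\begin{assump}\label{assump}
There is an increasing polynomial $\mu$ such that the following hold for matrices with dimensions at most $m$.
\begin{enumerate}
\item A product $XY$ can be computed with error at most $\mu(m)\uu\|X\|\|Y\|$ in $O(\TMM(m))$ operations.
\item A full QR factorization of $X$ can be computed in $O(\TMM(m))$ operations. The computed $R$ is exactly upper triangular, and some unitary $Q'$ satisfies $\|Q-Q'\|\le\mu(m)\uu$ and $\|Q'R-X\|\le\mu(m)\uu\|X\|$.
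\item Fair random bits, and standard complex Gaussians up to error $O(\uu)$, are available at unit cost.
\end{enumerate}
\end{assump}

The first two items hold for the classical algorithms, and by \cite{DDHK,DDH} for every $\omega$ above the exponent of matrix multiplication. RQ factorizations are obtained from QR by transposing and reversing indices.

Our algorithms share three parameters, all powers of two:
\begin{itemize}
\item $\ell$ is the least power of two with $2^\ell\ge(nL)^3$. Thus $\ell\ge8$ and $\ell=O(\log n+\log L)=O(L)$.
\item $M\ge\max\{2^\ell,\mu(4n)\}$ is fixed in Section \ref{sec:shatter} and satisfies $\log M=O(L)$.
\item $\delta=M^{-C_*}$, where $C_*$ is a large integer constant.
\end{itemize}
We require $\uu\le\delta^5$, which amounts to $O(L)$ bits.

\medskip\noindent\textbf{Convention.} We write $x\lesssim y$ if $x\le M^Cy$ for a constant $C$ that is independent of the input, of $n$ and $\varepsilon$, and of $C_*$. In particular, $x\gtrsim1$ means $x\ge M^{-C}$. The constant in a conclusion may depend on those in the hypotheses. Only finitely many such constants occur, because errors in loops and recursions are tracked explicitly. We choose $C_*$ last, so any quantity $\lesssim\delta$ may be assumed to be smaller than any quantity $\gtrsim1$. Constants in operation counts may depend on $C_*$.

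\subsection{Pseudospectral Shattering}\label{sec:shatter}
Since we do not work over a grid, we express shattering as follows.

\begin{defn}
An $m\times m$ pencil $(A,B)$ is \emph{$K$-separated} if $\|A\|,\|B\|\le K$, it has $m$ eigenvalues of modulus at most $K$ that are pairwise at least $1/K$ apart, and
\begin{equation}\label{eq:sep}
\smin(A-zB)\ge\dist(z,\Lambda(A,B))/K\qquad\text{for all }z\in\C.
\end{equation}
\end{defn}

The following is established in \cite[Theorem 3.12 and its proof]{DDS}.

\begin{thm}[Demmel, Dumitriu, and Schneider]\label{thm:shatter}
Let $\|A\|,\|B\|\le1$, $0<\gamma<\frac12$, and $\alpha>0$. Let $(\widetilde A,\widetilde B)=(A+\gamma G_1,B+\gamma G_2)$, where $G_1,G_2$ are independent Ginibre matrices, meaning that their entries are i.i.d.\ $\mathcal N_\C(0,\frac1n)$. With probability $1-O(1/n)-n^{2-2\alpha}/\gamma^2$, we have $\|G_1\|,\|G_2\|\le4$ and $\smin(\widetilde B)\ge n^{-\alpha}$, and the matrix $n^{-\alpha}\widetilde B^{-1}\widetilde A$ has eigenvalue gap greater than $\gamma^4n^{-(8\alpha+13)/3}$ and an eigenvector matrix with condition number less than $n^{\alpha+2}/\gamma$.
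\end{thm}

Take $\gamma=\varepsilon/16$ and $n^\alpha=n^{3/2}/\gamma$. Writing $\widetilde A-z\widetilde B=\widetilde BV(\Lambda-zI)V^{-1}$, we see that with probability $1-O(1/n)$,
\begin{equation}\label{eq:event}
(\widetilde A,\widetilde B)\text{ is $K_0$-separated and within $\varepsilon/4$ of }(A,B),
\end{equation}
where $K_0=(2n/\varepsilon)^{C_0}\ge32$ for an absolute constant $C_0$. We let $M$ be the least power of two with $M\geq\max\{2^\ell,\mu(4n),4nK_0\}$.

\begin{lem}\label{lem:basis}
Let $(A,B)$ be $m\times m$ and $K$-separated, and let $V$ be a matrix of unit right eigenvectors. Then $\smin(B)\ge1/K$ and $\|V^{-1}\|\le\sqrt mK^2$.
\end{lem}
\begin{proof}
For the first bound, divide \eqref{eq:sep} by $|z|$ and let $z\to\infty$. As $z\to\lambda_i$, the matrix $(\lambda_i-z)(A-zB)^{-1}B$ tends to column $i$ of $V$ times row $i$ of $V^{-1}$. By \eqref{eq:sep}, that row has norm at most $K^2$.
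\end{proof}

\begin{defn}
A $k\times k$ pencil $(A',B')$ is an \emph{$\eta$-restriction} of the $m\times m$ pencil $(A,B)$, \emph{via $U$}, if there are $U,W\in\C^{m\times k}$ with orthonormal columns such that $\|AU-WA'\|\le\eta$ and $\|BU-WB'\|\le\eta$.
\end{defn}

An $\eta'$-restriction (via $U'$) of an $\eta$-restriction (via $U$) is an $(\eta+\eta')$-restriction via $UU'$. Every subproblem can therefore be compared directly with the original pencil, so the loss in the next lemma is incurred once and not at every level. Errors in pseudospectra are accumulated additively in \cite{BGKS,DDS}, and Colbrook \cite{Col} uses a direct comparison of this kind for matrices.

\begin{lem}\label{lem:restrict}
Let $(A,B)$ be a $K$-separated pencil of size at most $n$, with $K\ge32$, and let $\eta\le K^{-4}$. Then every $\eta$-restriction $(A',B')$ is $4nK$-separated, and its eigenvalues lie within $4K^2\eta$ of distinct eigenvalues of $(A,B)$.
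\end{lem}
\begin{proof}
Put $\Delta(z)=\dist(z,\Lambda(A,B))$. Since $1+|z|\le2K+\Delta(z)$,
\begin{equation}\label{eq:restrict}
\smin(A'-zB')\ge\smin(A-zB)-(1+|z|)\eta\ge\frac{\Delta(z)}{2K}-2K\eta .
\end{equation}
Hence $B'$ is invertible, and $\Lambda(A',B')$ lies in the disjoint disks of radius $4K^2\eta\le1/(8K)$ about the eigenvalues $\lambda_i$ of $(A,B)$.

Let $E=(WA'-AU)U^H$ and $F=(WB'-BU)U^H$. For $0\le t\le1$ the pencil $(A+tE,B+tF)$ also obeys \eqref{eq:restrict}, so by continuity each disk contains exactly one eigenvalue of $(A+E,B+F)$. Because $(A+E)U=WA'$ and $(B+F)U=WB'$, the eigenvalues of $(A',B')$ are among these, counted with multiplicity. They therefore occupy distinct disks, and are at least $3/(4K)$ apart.

On the circle $|z-\lambda_i|=1/(2K)$, the right side of \eqref{eq:restrict} is at least $1/(8K^2)$. Each residue of $(A'-zB')^{-1}$ thus has norm at most $4K$. This function has simple poles and vanishes at infinity, so $\|(A'-zB')^{-1}\|\le4nK/\dist(z,\Lambda(A',B'))$. The bounds on the norms and on the moduli of the eigenvalues are immediate.
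\end{proof}

\section{Locating a Spectral Split}\label{sec:search}
The goal of this section is a circle that has a constant fraction of the eigenvalues on each side, few eigenvalues near it, and none very near it.

\subsection{Fast Band Reduction}
Call a pencil \emph{$b$-Hessenberg} if $B$ is upper triangular and $A(i,j)=0$ for $i>j+b$. Fast unitary reduction to condensed form goes back to Sch\"onhage \cite{Sch}, and Sobczyk \cite{Sob} proved that his Hermitian reduction is stable. Pipelined bulge chasing \cite{BLS} and staged reduction of pencils \cite{DK} are also standard. We prove the version needed here, which treats general pencils in floating point and can be stopped early.

\begin{thm}\label{thm:band}
Let $b_0\le m\le2n$ be powers of two, and let $(A,B)$ be $m\times m$ with $\|A\|,\|B\|\lesssim1$. In $O(\TMM(m)\log(2m/b_0))$ operations, an inverse-free algorithm computes a $b_0$-Hessenberg pencil at distance $\lesssim\uu$ from a pencil unitarily equivalent to $(A,B)$.
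\end{thm}

The main task is to pass from $2b$-Hessenberg to $b$-Hessenberg form. Partition both matrices into $N\times N$ blocks of size $b$, where $N=m/b$. Until the end of the proof, rows and columns mean block rows and block columns, and those with index above $N$ are ignored. Column $j$ of $A$ has \emph{depth} $i$ if its blocks below row $i$ are zero. Define the sets of \emph{bulge columns}
$$\Sigma_{2f}=\{f+3,f+6,\dots\},\qquad\Sigma_{2f+1}=\{f+2,f+5,\dots\}\qquad(f\geq0).$$
A pencil has \emph{pattern $t$} if $B$ is upper triangular and $A$ satisfies the following:
\begin{itemize}
\item each column $j\le\lceil t/2\rceil$ is \emph{finished}, meaning that it has depth $j+1$ and $A_{j+1,j}$ is upper triangular;
\item each column $j\in\Sigma_t$ has depth $j+3$;
\item every other column $j$ has depth $j+2$.
\end{itemize}
A $2b$-Hessenberg pencil has pattern $0$, and a pencil with pattern $2N$ is $b$-Hessenberg. Let $\Pi_t$ set to zero the entries that pattern $t$ requires to vanish. All of these entries lie below the diagonal.

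\emph{Round $t$} uses the pairs $(j,k)=(j,j+2)$ for $j\in\Sigma_t$, together with $(j,k)=(f+1,f+2)$ if $t=2f$. The indices $k$ that occur are exactly those in $\Sigma_{t+1}$, so the sets $\{k,k+1\}$ are disjoint. The round has two stages.
\begin{enumerate}
\item[(i)] For each pair, take a QR factorization of $\binom{A_{k,j}}{A_{k+1,j}}$, and apply $Q^H$ to rows $k,k+1$ of both matrices.
\item[(ii)] For each pair, take an RQ factorization of the part of $B$ in rows and columns $k,k+1$, and apply $Q^H$ from the right to columns $k,k+1$ of both matrices.
\end{enumerate}
Algorithm \ref{alg:chase} accumulates $s$ consecutive rounds while reading only blocks within $O(s)$ of the diagonal. It multiplies banded matrices using dense blocks of size $O(sb)$, and sets entries outside the band of each product to zero.

\begin{algorithm}[h]
\caption{Accumulated Bulge Chasing (\alg{CHASE})\\
\textbf{Input:} A pencil $\PP$ with pattern $t$, and a power of two $s\le2N$.\\
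\textbf{Output:} Nearly unitary $U,V$ of block bandwidth $s$ such that $U^H\PP V$ nearly has pattern $t+s$.}\label{alg:chase}
\begin{algorithmic}[1]
\State Let $\PP_0$ be $\PP$ with all blocks $(i,j)$ such that $j-i>2s$ treated as zero
\If{$s=1$} \Return the left and right factors $U,V$ of round $t$ for $\PP_0$
\EndIf
\State $[U_1,V_1]=\alg{CHASE}(\PP_0,t,s/2)$
\State $\PP_1=\Pi_{t+s/2}(U_1^H\PP_0V_1)$
\State $[U_2,V_2]=\alg{CHASE}(\PP_1,t+s/2,s/2)$
\State \Return $U=U_1U_2$, $V=V_1V_2$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:band}]
\textbf{1. An exact round $t$ turns pattern $t$ into pattern $t+1$.}
Consider a pair $(j,k)$. Pattern $t$ assigns depth $k+1$ to column $j$, depth at most $k-1$ to the columns on its left, and depth at least $k+1$ to those on its right. Mixing rows $k$ and $k+1$ therefore destroys no required zero. It leaves column $j$ with depth $k$ and with $A_{k,j}$ upper triangular. So stage (i) removes all bulges, and it finishes column $f+1$ when $t=2f$. In $B$ it creates fill only in the diagonal $2\times2$ blocks with indices $k,k+1$, and stage (ii) removes this fill. In $A$, stage (ii) mixes the unfinished columns $k$ and $k+1$, of depths $k+2$ and $k+3$. The new bulge columns are thus the $k\in\Sigma_{t+1}$.

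\medskip\noindent\textbf{2. \alg{CHASE} is stable.}
By induction, the blocks $(i,j)$ of $U$ and $V$ vanish for $|i-j|>s$. We claim that $U$ and $V$ are within $e_s$ of unitary matrices and that
\begin{equation}\label{eq:chase}
\|(I-\Pi_{t+s})(U^H\PP V)\|_F\le e_s\|\PP\|_F,\qquad e_s=C^{\log_2s}e_1,
\end{equation}
where $C$ is an absolute constant and $e_1\lesssim\uu$. Since $s\le4n$, this gives $e_s\lesssim\uu$. Here $\|\PP\|_F$ is the Frobenius norm of the two matrices side by side. We take $e_1$ large enough that each computed product $XY$ has Frobenius error at most $e_1\|X\|\|Y\|$.

The pencil $U^H(\PP-\PP_0)V$ is supported on blocks with $j-i\ge1$, so it does not contribute to \eqref{eq:chase}. It suffices to treat $\PP_0$, which satisfies $\|\PP_0\|_F\le\|\PP\|_F$. For $s=1$ the claim follows from Step 1 and Assumption \ref{assump}. For $s>1$, the first recursive call gives $U_1^H\PP_0V_1=\PP_1+\mathcal E$ with $\|\mathcal E\|_F=O(e_{s/2})\|\PP\|_F$ and $\|\PP_1\|_F\le2\|\PP\|_F$. The pencil $\PP_1$ has pattern $t+s/2$ exactly, so the inductive hypothesis applies to the second call. Now
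$$(U_1U_2)^H\PP_0V_1V_2=U_2^H\PP_1V_2+U_2^H\mathcal EV_2 .$$
After $I-\Pi_{t+s}$ is applied, both terms on the right are $O(e_{s/2})\|\PP\|_F$. The products $U_1U_2$ and $V_1V_2$ are within $O(e_{s/2})$ of unitary matrices, and rounding them adds $O(e_1)$. All of these constants are absolute, which proves the claim.

\medskip\noindent\textbf{3. One halving costs $O(\TMM(m))$.}
Apart from its recursive calls, a call with parameter $s$ performs $O(N/s)$ products and factorizations of size $O(sb)$. Within $\alg{CHASE}(\PP,0,2N)$ there are $2N/s$ such calls. Since $\omega>2$, the total cost is
$$O\Big(\sum_{s=1,2,4,\dots,2N}(N/s)^2(sb)^\omega\Big)=O((Nb)^\omega)=O(\TMM(m)).$$
We then replace $\PP$ by $\Pi_{2N}(U^H\PP V)$, using four dense products.

\medskip\noindent\textbf{4. Repetition.}
A QR factorization of $B$ makes the pencil $m$-Hessenberg, and we follow it with $\log_2(m/b_0)$ halvings. By \eqref{eq:chase}, each is a unitary equivalence up to an error $\lesssim\uu$. These errors add.
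\end{proof}

\begin{lem}\label{lem:det}
Let $(A,B)$ be $m\times m$ and $M$-separated, with $m\le n$. After $O(\TMM(m)\log L)$ operations of preprocessing, the following holds. For any $z$ with $|z|\lesssim1$ and $\dist(z,\Lambda(A,B))\gtrsim1$, given with error $\lesssim\uu$, we can compute $|\det(A-zB)|$ with relative error $\lesssim\uu$ in $O(m^2+\TMM(m)/L^4)$ operations, without inversion.
\end{lem}
\begin{proof}
Replacing $(A,B)$ by $(A\oplus I,B\oplus0)$ makes the size a power of two and leaves the determinant unchanged. Apply Theorem \ref{thm:band}, taking for $b_0$ the largest power of two that is at most $\max\{1,mL^{-4/(\omega-2)}\}$. Then $\log(2m/b_0)=O(\log L)$. Call the result $(H_A,H_B)$.

The matrix $H_A-zH_B$ is block Hessenberg with blocks of size $b_0$. Triangularize it with $O(m/b_0)$ QR factorizations, each applied to at most two block rows. This costs $O(m^2b_0^{\omega-2})=O(m^2+\TMM(m)/L^4)$. Backward errors add, so the result is unitarily equivalent to $Y+E$, where $Y=(A-zB)\oplus I$ and $\|E\|\lesssim\uu$. Return the product of the moduli of its diagonal entries. By \eqref{eq:sep} we have $\|Y^{-1}E\|\lesssim\uu$, and $|\det(Y+E)/\det Y|$ lies between $(1-\|Y^{-1}E\|)^{2m}$ and $(1+\|Y^{-1}E\|)^{2m}$.
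\end{proof}

\subsection{Counting Eigenvalues}
For the rest of the section, $(A,B)$ is $M$-separated with eigenvalues $\lambda_1,\dots,\lambda_m$, where $2\le m\le n$. Define
$$J(c,r)=\frac1m\log_2|\det B|+\frac1m\sum_{i=1}^m\log_2\max\{r,|\lambda_i-c|\}.$$
By Jensen's formula, this is the mean of $\frac1m\log_2|\det(A-zB)|$ over the circle $|z-c|=r$. It is $1$-Lipschitz in $\log_2r$. Let $\theta(c,r)$ be the fraction of the eigenvalues with $|\lambda_i-c|\le r$, and let $\phi(c,r)=J(c,2r)-J(c,r)$. Comparing term by term gives
\begin{equation}\label{eq:soft}
\theta(c,r)\le\phi(c,r)\le\theta(c,2r).
\end{equation}

To keep a circle away from the spectrum, we perturb its radius. Let $2^{-15}\ell^{-2}\le\tau\le1$, and put $\xi=\tau2^{-\ell-2}$. The routine $\alg{JITTER}(r,\tau)$ returns $r'=r(1+j\xi)$, with $j$ uniform in $\{1,\dots,2^\ell\}$. For a fixed center $c$, each $|\lambda_i-c|$ is at distance less than $r\xi/2$ from at most one possible value of $r'$. Hence, with probability at least $1-n2^{-\ell}$,
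\begin{equation}\label{eq:jitter}
0\le\log_2\frac{r'}r\le\frac\tau2\qquad\text{and}\qquad\left|\frac{|\lambda_i-c|}{r'}-1\right|\ge\frac\xi4\quad\text{for all }i.
\end{equation}
These inequalities have enough slack to absorb a relative error $\lesssim\uu$ in $r'$.

\begin{lem}\label{lem:count}
Let $|c|\lesssim1$ and $1\lesssim r\lesssim1$, and let $\tau$ be as above. With probability at least $1-n2^{-\ell}$, we can compute $J(c,r)$ to within $\tau$ at the cost of $O(\ell/\tau)$ determinants from Lemma \ref{lem:det}.
\end{lem}
\begin{proof}
Let $r'=\alg{JITTER}(r,\tau)$ and assume \eqref{eq:jitter}. Then $|J(c,r')-J(c,r)|\le\tau/2$. Let $q=O(\ell/\tau)$ be the least power of two with $q\ge4\tau^{-1}\log_2(8/\xi)$, and let $z_k=c+r'e^{2\pi\mathrm ik/q}$. For each eigenvalue,
$$\prod_{k=1}^q|z_k-\lambda_i|=|(r')^q-(\lambda_i-c)^q|=\max\{r',|\lambda_i-c|\}^q\,|1-w_i^q|$$
for some $w_i$ with $|w_i|\le1-\xi/8$. Since $\xi/8\le|1-w_i^q|\le2$, it follows that
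$$\left|\frac1{mq}\log_2\prod_{k=1}^q|\det(A-z_kB)|-J(c,r')\right|\le\frac{\log_2(8/\xi)}q\le\frac\tau4 .$$
The nodes are at distance at least $r\xi/4\gtrsim1$ from the spectrum. They can be computed with error $\lesssim\uu$ in $O(q)$ operations, by angle bisection and repeated multiplication. Lemma \ref{lem:det} therefore gives the product with relative error $\lesssim\uu$. Because $1/(mq)\le\tau/8$, its binary exponent is an accurate enough substitute for its logarithm. This exponent has size $O(mqL)$, so it can be found with $O(\ell)$ multiplications and comparisons.
\end{proof}

\subsection{Choosing a Circle}
Algorithm \ref{alg:circle} first follows a majority of the eigenvalues into smaller and smaller disks, until they no longer fit. It then selects a sparsely populated radius. The ingredients come from polynomial root-finding: Weyl's subdivision, counting by evaluation at roots of unity (see \cite{IP}), and balanced splitting circles \cite{NR}. We write $\widehat\phi$ for the estimate of $\phi$ obtained from two applications of Lemma \ref{lem:count} with $\tau=2^{-15}$.

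\begin{algorithm}[h]
\caption{Dividing Circle Finder (\alg{CIRCLE})\\
\textbf{Input:} $A,B\in\C^{m\times m}$.\\
\textbf{Requires:} $2\le m\le n$, and $(A,B)$ is $M$-separated.\\
\textbf{Output:} A center $c$ and a radius $\rho$.}\label{alg:circle}
\begin{algorithmic}[1]
\State Run the preprocessing of Lemma \ref{lem:det}; set $c=0$, $r=M$, and $h=1/\ell$
\State $\mathcal G=\{c+\frac r{16}(x+\mathrm iy):x,y\in\mathbb Z,\ |x|,|y|\le16\}$
\If{some $c'\in\mathcal G$ has $\widehat\phi(c',r/4)\ge3/4$}
\State Set $(c,r)=(c',r/2)$; abort if $r<1/(2M)$, and otherwise go to line 2
\EndIf
\State Choose $c'\in\mathcal G$ maximizing $\widehat\phi(c',r/16)$, and set $(c,r)=(c',r/8)$
\State For $0\le j\le\ell$, compute an estimate $\widehat J_j$ of $J(c,r2^{jh})$ with $\tau=h^2/8$
\State Choose $j\in\{1,\dots,\ell-1\}$ minimizing $\widehat J_{j+1}-2\widehat J_j+\widehat J_{j-1}$
\State \Return $c$ and $\rho=\alg{JITTER}(r2^{jh},h/2)$
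\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:circle}
\alg{CIRCLE} takes $O(\TMM(m)\log L+m^2(L\ell+\ell^4))$ operations. With probability $1-O(n^{-2})$, it returns $|c|\le3M$ and $\frac1{16M}\le\rho\le M$ such that the numbers $\zeta_i=(\lambda_i-c)/\rho$ have the following properties.
\begin{enumerate}
\item[\textup{(a)}] At least $m/4000$ of them lie on each side of the unit circle.
\item[\textup{(b)}] At most $6m/\ell$ of them satisfy $\big|\log_2|\zeta_i|\big|\le1/(4\ell)$.
\item[\textup{(c)}] All of them satisfy $\big||\zeta_i|-1\big|\ge4^{-\ell}$.
\end{enumerate}
\end{thm}
\begin{proof}
The loop runs $O(L)$ times and $|\mathcal G|=1089$. Lines 2--6 thus use $O(L\ell)$ determinants, and line 7 uses $O(\ell^4)$. The total is $O(L^4)$, so Lemma \ref{lem:det} gives the operation count. All centers are dyadic numbers that are stored exactly, and they have modulus at most $2\sqrt2M$. The bounds on $\rho$ follow because $1/(2M)\le r\le M$ when the loop ends. There are $O(L)$ calls to \alg{JITTER}, so all of them succeed with probability $1-O(Ln2^{-\ell})=1-O(n^{-2})$. Assume that they do. Then every $\widehat\phi$ has error at most $2^{-14}$.

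\medskip\noindent\textbf{1. The split is balanced.}
We have $\theta(c,r)>1/2$ at every visit to line 2. This holds initially, and it is preserved by \eqref{eq:soft}. The disk therefore contains two eigenvalues, so $2r\ge1/M$ and the algorithm does not abort.

When the loop ends, \eqref{eq:soft} gives $\theta(c',r/4)<4/5$ for all $c'\in\mathcal G$. The disks of radius $r/16$ about the points of $\mathcal G$ cover the current disk, so one of them has $\theta\ge1/2178$. The point chosen in line 6 consequently satisfies
$$\theta(c',r/8)\ge\phi(c',r/16)\ge\tfrac1{2178}-2^{-13}>\tfrac1{4000}.$$
After line 6, then, $\theta(c,r)>1/4000$ and $\theta(c,2r)<4/5$. Since $r<\rho<2r$, this proves (a).

\medskip\noindent\textbf{2. Few eigenvalues are near the circle.}
Let $t_i=\log_2(|\lambda_i-c|/r)\in[-\infty,\infty)$. The exact value of the second difference in line 8 is
$$\Delta_j=\frac1m\sum_{i=1}^m\max\{0,\,h-|t_i-jh|\}.$$
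We have $\sum_j\Delta_j\le h$, so some $\Delta_j$ is at most $h/(\ell-1)\le2h^2$. Each $\Delta_j$ is estimated to within $h^2/2$, so the chosen index has $\Delta_j\le3h^2$. Hence at most $6mh$ indices $i$ satisfy $|t_i-jh|\le h/2$. As $0\le\log_2(\rho/r)-jh\le h/4$, we obtain (b). Finally, (c) follows from \eqref{eq:jitter}, since here $\xi/4=2^{-\ell}/(32\ell)\ge4^{-\ell}$.
\end{proof}

\section{Inverse-Free Divide-and-Conquer}\label{sec:dnc}

\subsection{Motivation}
Repeated squaring drives the eigenvalues inside the unit circle to zero and those outside to infinity. For the circle of Theorem \ref{thm:circle}, the slowest eigenvalue needs $O(\ell)$ steps, while all but $6m/\ell$ need only $O(\log L)$. We therefore pause after $O(\log L)$ steps and remove numerical null spaces of the two matrices.

At that point the singular values need not have a gap, so these null spaces need not be close to any deflating subspace. This does no harm. Removing them is a small backward perturbation of the squared pencil, and the spectral projector for the whole unit disk is insensitive to such perturbations.

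\subsection{Numerical Building Blocks}

\subsubsection{Implicit Repeated Squaring (IRS)}
For $r\ge1$ define
$$d_r(A,B)=\min_{1\le|w|\le r}\smin(B-wA),\qquad P(A,B)=\frac1{2\pi}\int_0^{2\pi}(B-e^{\mathrm it}A)^{-1}B\,dt,$$
where the second definition requires $d_1(A,B)>0$. In that case the Weierstrass form gives invertible $X,Y$ with $XAY=\diag(N_1,I)$ and $XBY=\diag(I,N_2)$, where $N_1$ and $N_2$ have spectral radius less than one. Expanding in geometric series shows that $P(A,B)=Y\diag(I,0)Y^{-1}$. This is the spectral projector onto the right deflating subspace for the eigenvalues inside the unit circle.

\begin{lem}\label{lem:proj}
Suppose that $\|A\|,\|B\|\lesssim1$ and $d_r(A,B)\gtrsim1$, and let $P=P(A,B)$.
\begin{enumerate}
\item[\textup{(a)}] $\|P\|\lesssim1$, and $\|(I-P)x\|\lesssim\|Ax\|$ for every $x$.
\item[\textup{(b)}] $\|AP\|\lesssim1/r$.
\item[\textup{(c)}] A perturbation of the pencil of size $\eta\lesssim\delta$ changes $P$ by $\lesssim\eta$ and preserves its rank.
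\end{enumerate}
\end{lem}
\begin{proof}
The bound on $\|P\|$ is immediate. For the rest of (a), average $I-(B-wA)^{-1}B=-w(B-wA)^{-1}A$ over $|w|=1$. For (b), the function
$$A(B-wA)^{-1}B=w^{-1}B(B-wA)^{-1}B-w^{-1}B$$
is holomorphic on $1\le|w|\le r$, so $AP$ equals its mean over $|w|=r$. There the first term has norm at most $\|B\|^2/(r\,d_r(A,B))$, and the second has mean zero. For (c), use the identity $X^{-1}-Y^{-1}=X^{-1}(Y-X)Y^{-1}$ in the integrand. Projectors at distance less than one have equal rank.
\end{proof}

One step of repeated squaring \cite{Mal,BDG} takes a full QR factorization of $\binom{B}{-A}\in\C^{2m\times m}$. If $(Q_1\ Q_2)$ denotes the last $m$ rows of $Q^H$, the step returns $(A',B')=(Q_1A,Q_2B)$. We write $\alg{IRS}(A,B,p)$ for $p$ such steps. Related bounds on the unit circle appear in \cite{Mal,BDG,DDSproj}. We need a version for annuli, which we prove directly.

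\begin{lem}\label{lem:IRS}
Suppose that $\|A\|,\|B\|\lesssim1$, that $d_r(A,B)\gtrsim1$ for some $r\in[1,2]$, and that $p\lesssim1/\delta$. Let $(A_p,B_p)$ be the computed output of $\alg{IRS}(A,B,p)$, where the input may carry an error $\lesssim\uu$. Then $\|A_p\|,\|B_p\|\lesssim1$, and the following hold.
\begin{enumerate}
\item[\textup{(a)}] $d_{r_p}(A_p,B_p)\ge\frac12d_r(A,B)$, where $r_p=\min\{r^{2^p},\delta^{-3}\}$.
\item[\textup{(b)}] $\|P(A_p,B_p)-P(A,B)\|\lesssim\delta^4$.
\item[\textup{(c)}] If $Av=\lambda Bv$ with $\|v\|=1$ and $|\lambda|\le1$, then $\|A_pv\|\lesssim|\lambda|^{2^p}+2^p\uu$. The same holds with the roles of $A$ and $B$ exchanged.
\end{enumerate}
\end{lem}
\begin{proof}
First consider one exact step. It does not increase norms. Since $Q_1B=Q_2A$,
\begin{equation}\label{eq:square}
B'-w^2A'=(Q_2\pm wQ_1)(B\mp wA),\qquad A'-\lambda^2B'=(Q_1+\lambda Q_2)(A-\lambda B).
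\end{equation}
The rows of $(Q_1\ Q_2)$ are orthonormal. For a unit vector $y$ and $|w|\ge1$, the parallelogram law therefore gives $\|y^H(Q_2\pm wQ_1)\|\ge1$ for at least one sign. By \eqref{eq:square}, $d_{s^2}(A',B')\ge d_s(A,B)$ for every $s\ge1$. The same identity gives
$$\tfrac12\big[(B-wA)^{-1}+(B+wA)^{-1}\big]B=(B'-w^2A')^{-1}B',$$
and averaging over $|w|=1$ shows that $P(A',B')=P(A,B)$.

By Assumption \ref{assump}, a computed step is an exact step preceded and followed by perturbations of relative size $O(\mu(2n)\uu)$. Since $p\uu\lesssim\delta^4$, the norms stay $\lesssim1$, and all the perturbations are $\lesssim\uu$ uniformly in the step. Each of them lowers $d_s$ by $\lesssim\delta^{-3}\uu$ for any $s\le\delta^{-3}$. As $r_{j+1}\le r_j^2$, the total loss in $d_{r_j}(A_j,B_j)$ up to any step $j\le p$ is $\lesssim p\delta^{-3}\uu\lesssim\delta$. This proves (a). It also keeps $d_1$ above $\frac12d_r(A,B)$ throughout, so Lemma \ref{lem:proj}(c) applies to every perturbation with the same constant. Summing the changes in $P$ gives (b).

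By \eqref{eq:square}, an exact step at most doubles $\|(A_j-\lambda^{2^j}B_j)v\|$, and each perturbation adds $\lesssim\uu$ to it. This gives (c), and the other identity in \eqref{eq:square} gives the exchanged version.
\end{proof}

\subsubsection{NULL and TRIM}
The next routine is a form of the randomized rank-revealing factorization of \cite{DDH}. Given $X\in\C^{m\times m}$, the routine $[Z,k]=\alg{NULL}(X)$ draws a standard complex Gaussian matrix $G$ and takes a QR factorization of $X^HG$. It lets $Z$ be $Q$ with its columns reversed. Finally, $k\geq0$ is the largest integer such that each of the first $k$ columns of the computed product $XZ$ has computed norm at most $\delta$.

\begin{lem}\label{lem:null}
Let $m\le n$ and $\|X\|\lesssim1$. Then $Z$ is at distance $\lesssim\uu$ from a unitary matrix, and $\|XZ(:,1{:}k)\|\lesssim\delta$. If $X$ has at least $k_0$ singular values that are at most $\delta^2$, then $k\ge k_0$ with probability $1-O(n^{-2})$.
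\end{lem}
\begin{proof}
Only the last claim needs proof, and it is clear if $k_0=m$. Let $j=m-k_0\geq1$. Using the SVD, write $X=U_1X_1+X_2$, where $U_1\in\C^{m\times j}$ has orthonormal columns and $\|X_2\|\le\delta^2$. Let $G_0$ be the first $j$ columns of $G$. Then $G_0^HU_1$ is a $j\times j$ standard complex Gaussian matrix, so $\mathbb P[\smin(G_0^HU_1)<t]\le jt^2$ by \cite{Ede}. Recall that $M\ge n^3$. With Markov's inequality for $\|G\|_F^2$, we get $\smin(G_0^HU_1)\ge1/M$ and $\|G\|_F\le M$ with probability $1-O(n^{-2})$.

Let $Y$ be the last $k_0$ columns of $Q$. Since $R$ is upper triangular, $\|G_0^HXY\|\lesssim\uu$. Therefore $\|(G_0^HU_1)X_1Y\|\lesssim\delta^2$, and so $\|XY\|\lesssim\delta^2$. All $k_0$ columns thus pass the test.
\end{proof}

We use \alg{NULL} in one step of Van Dooren's staircase reduction \cite{VD}. The routine $[Z,W,k,A',B']=\alg{TRIM}(A,B)$ sets $[Z,k]=\alg{NULL}(A)$ and lets $W$ be the Q-factor of $BZ$. It obtains $(A',B')$ by deleting the first $k$ rows and columns of $(W^HAZ,W^HBZ)$. If $\|A\|,\|B\|\lesssim1$, then
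\begin{equation}\label{eq:trim}
W^HAZ=\begin{pmatrix}0&*\\0&A'\end{pmatrix}+E,\qquad
W^HBZ=\begin{pmatrix}B_{11}&B_{12}\\0&B'\end{pmatrix}+F,\qquad\|E\|\lesssim\delta,\quad\|F\|\lesssim\uu .
\end{equation}
This remains true when $Z$ and $W$ are replaced by the nearby unitary matrices.

\subsubsection{DEFLATE}
Algorithm \ref{alg:deflate} combines these routines. Calls on empty matrices are skipped. We put $r_*=1+4^{-\ell-1}$.

\begin{algorithm}[h]
\caption{Two-Phase Deflating Subspace Finder (\alg{DEFLATE})\\
\textbf{Input:} $A,B\in\C^{m\times m}$ with $m\le n$, possibly with an error $\lesssim\uu$.\\
\textbf{Requires:} $\|A\|,\|B\|\lesssim1$; $d_{r_*}(A,B)\gtrsim1$; there is a basis $V$ of unit eigenvectors with $\|V^{-1}\|\lesssim1$; at most $6m/\ell$ eigenvalues satisfy $|\log_2|\lambda||\le1/(4\ell)$.\\
\textbf{Output:} An approximate orthonormal basis $U$ of $\range P(A,B)$.}\label{alg:deflate}
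\begin{algorithmic}[1]
\State $p_1=\lceil\log_2(16\ell\log_2(1/\delta))\rceil$ and $p_2=2\ell+2+\lceil\log_2(3\log_2(1/\delta))\rceil$
\State $[A_1,B_1]=\alg{IRS}(A,B,p_1)$
\State $[Z_1,W_1,k_1,A_2,B_2]=\alg{TRIM}(A_1,B_1)$ \Comment{remove zero eigenvalues}
\State $[Z_2,W_2,k_2,B_3^H,A_3^H]=\alg{TRIM}(B_2^H,A_2^H)$ \Comment{remove infinite eigenvalues}
\State Abort if $m-k_1-k_2>6m/\ell$
\State $[A_4,B_4]=\alg{IRS}(A_3,B_3,p_2)$
\State $[Z_3,k_3]=\alg{NULL}(A_4)$ and $Y=Z_3(:,1{:}k_3)$
\State \Return $U=Z_1\diag\big(I_{k_1},\ W_2(:,k_2+1{:}m-k_1)\,Y\big)$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:deflate}
\alg{DEFLATE} takes $O(\TMM(m)\log L)$ operations. If its requirements hold, then with probability $1-O(n^{-2})$ there is a matrix $U_0$, whose columns are an orthonormal basis of $\range P(A,B)$, such that $\|U-U_0\|\lesssim\delta$.
\end{thm}
\begin{proof}
We have $p_1=O(\log L)$ and $p_2=O(\ell)$. Line 6 costs $O(\ell(m/\ell)^\omega)=O(\TMM(m))$, so line 2 dominates the cost. Assume that the three calls to \alg{NULL} succeed in the sense of Lemma \ref{lem:null}. In the analysis we replace the $Z_i$ and $W_i$ by the nearby unitary matrices, which changes $U$ by $\lesssim\uu$. Note that $2^{p_1},p_2\lesssim1/\delta$.

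\medskip\noindent\textbf{1. The first phase leaves a small pencil.}
By Lemma \ref{lem:IRS}(a), $d_{r_*}(A_1,B_1)\gtrsim1$. Let $\mathcal S_0$ be the span of the eigenvectors with $|\lambda|<2^{-1/(4\ell)}$. Let $\mathcal S_\infty$ be the span of those with $|\lambda|>2^{1/(4\ell)}$, including $\lambda=\infty$. Lemma \ref{lem:IRS}(c), the choice of $p_1$, and the bound $\|V^{-1}\|\lesssim1$ give
$$\|A_1v\|\lesssim\delta^4\|v\|\quad(v\in\mathcal S_0),\qquad\|B_1v\|\lesssim\delta^4\|v\|\quad(v\in\mathcal S_\infty).$$
Lemma \ref{lem:null} now yields $k_1\ge\dim\mathcal S_0$.

Consider \eqref{eq:trim} for line 3. The block triangular pencil there has $d_1\gtrsim1$, and its leading block is $(0,B_{11})$, so $\smin(B_{11})\gtrsim1$. For a unit vector $v\in\mathcal S_\infty$, write $Z_1^Hv=\binom xy$. Then
$$\|B_{11}x+B_{12}y\|\lesssim\delta^4\qquad\text{and}\qquad\|B_2y\|\lesssim\delta^4.$$
The first bound gives $\|x\|\lesssim\|y\|+\delta^4$, so $\|y\|\gtrsim1$. Thus the map $v\mapsto y$ is injective on $\mathcal S_\infty$, and $B_2$ has norm $\lesssim\delta^4$ on its image. Consequently $B_2^H$ has at least $\dim\mathcal S_\infty$ singular values below $\delta^2$, and $k_2\ge\dim\mathcal S_\infty$. It follows that $m-k_1-k_2\le6m/\ell$, so the algorithm does not abort.

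\medskip\noindent\textbf{2. The small pencil determines the subspace.}
Apply \eqref{eq:trim} to line 4, take conjugate transposes, and exchange the two block rows and the two block columns. Together with line 3, this shows that for some unitary $W$ and $Z$, the pencil $(W^HA_1Z,W^HB_1Z)$ is at distance $\lesssim\delta$ from a pencil
$$\widehat A=\begin{pmatrix}0&*&*\\0&A_3&*\\0&0&*\end{pmatrix},\qquad
\widehat B=\begin{pmatrix}*&*&*\\0&B_3&*\\0&0&0\end{pmatrix},$$
with blocks of sizes $k_1$, $m-k_1-k_2$, and $k_2$. Explicitly, $Z=Z_1\diag(I,W_2')$, where $W_2'$ is $W_2$ with its first $k_2$ columns moved to the end.

Since $r_*\le2$, we have $d_{r_*}(\widehat A,\widehat B)\gtrsim1$. The matrix $(B_3-wA_3)^{-1}$ is a diagonal block of $(\widehat B-w\widehat A)^{-1}$, so $d_{r_*}(A_3,B_3)\gtrsim1$ as well. Put $P=P(A,B)$, $P_3=P(A_3,B_3)$, and $\widehat P=P(\widehat A,\widehat B)$. The definition of $\widehat P$, Lemma \ref{lem:IRS}(b), and Lemma \ref{lem:proj}(c) give
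\begin{equation}\label{eq:Phat}
\widehat P=\begin{pmatrix}I&*&*\\0&P_3&*\\0&0&0\end{pmatrix},\qquad\|P-Z\widehat PZ^H\|\lesssim\delta .
\end{equation}
The first two block columns of $\widehat P$ span $\C^{k_1}\oplus\range P_3\oplus0$. This is the whole range of $\widehat P$, because the rank of a projector equals its trace.

\medskip\noindent\textbf{3. The second phase finds $\range P_3$.}
The choice of $p_2$ ensures that $r_*^{2^{p_2}}\ge\delta^{-3}$. By Lemma \ref{lem:IRS}, $d_{\delta^{-3}}(A_4,B_4)\gtrsim1$, and $P_4=P(A_4,B_4)$ satisfies $\|P_4-P_3\|\lesssim\delta^4$. Lemma \ref{lem:proj}(b) gives $\|A_4P_4\|\lesssim\delta^3$, so $k_3\ge\rank P_4$. Lemma \ref{lem:proj}(a) gives $\|(I-P_4)Y\|\lesssim\|A_4Y\|\lesssim\delta$. Hence $P_4Y$ has full column rank, and $k_3\le\rank P_4$. We conclude that $k_3=\rank P_3$ and $\|(I-P_3)Y\|\lesssim\delta$.

\medskip\noindent\textbf{4. Conclusion.}
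By Steps 2 and 3, $U$ has $k_1+k_3=\rank\widehat P=\rank P$ orthonormal columns, and $Z^HU$ is at distance $\lesssim\delta$ from a matrix with columns in $\range\widehat P$. By \eqref{eq:Phat}, $\|U-PU\|\lesssim\delta$. The singular values of $PU$ therefore differ from one by $\lesssim\delta$, and we may take $U_0$ to be its orthonormal polar factor.
\end{proof}

\subsection{Divide-and-Conquer Routine}
Algorithm \ref{alg:EIG} has the same recursive shape as the eigensolvers of \cite{BGKS,DDS}. If a subroutine aborts, or a division by zero is attempted, the whole computation stops and counts as a failure.

\begin{algorithm}[h]
\caption{Divide-and-Conquer Eigensolver (\alg{EIG})\\
\textbf{Input:} $A,B\in\C^{m\times m}$ with $m\le n$.\\
\textbf{Output:} Approximate unit eigenvectors $T$, and a diagonal matrix $D$ of approximate eigenvalues.}\label{alg:EIG}
\begin{algorithmic}[1]
\If{$m=1$} \Return $T=1$ and $D=A/B$
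\EndIf
\State $[c,\rho]=\alg{CIRCLE}(A,B)$
\State $U_1=\alg{DEFLATE}(A-cB,\rho B)$ and $U_2=\alg{DEFLATE}(\rho B,A-cB)$
\State Let $m_i$ be the number of columns of $U_i$; abort unless $m_1+m_2=m$ and $m_1,m_2\ge m/4000$
\For{$i=1,2$}
\State Let $W_i$ be the first $m_i$ columns of the Q-factor of $BU_i$
\State $[T_i,D_i]=\alg{EIG}(W_i^HAU_i,\ W_i^HBU_i)$
\EndFor
\State \Return $T=(U_1T_1\ \ U_2T_2)$ and $D=\diag(D_1,D_2)$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:EIG}
Let $(\widetilde A,\widetilde B)$ be $n\times n$ and $K_0$-separated, and let it be passed to \alg{EIG} with an error $\lesssim\uu$. With probability $1-O(1/n)$, its eigenvalues $\lambda_j$ can be ordered so that the columns $t_j$ of $T$ satisfy
$$|D_{jj}-\lambda_j|\lesssim\delta,\qquad\big|\|t_j\|-1\big|\lesssim\delta,\qquad\|(\widetilde A-D_{jj}\widetilde B)t_j\|\lesssim\delta\qquad(1\le j\le n).$$
\end{thm}
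\begin{proof}
\textbf{1. One split produces two restrictions.}
Suppose that the current pencil $(A,B)$ is $M$-separated, and assume the conclusions of Theorem \ref{thm:circle}. The two pencils passed to \alg{DEFLATE} have the eigenvectors of $(A,B)$, with eigenvalues $\zeta_j$ and $1/\zeta_j$ respectively. For $1/r_*\le|z|\le r_*$, inequality \eqref{eq:sep} and Theorem \ref{thm:circle}(c) give
$$\smin(A-cB-z\rho B)\ge\frac{\rho\,4^{-\ell}}{2M}\gtrsim1 .$$
Hence both pencils have $d_{r_*}\gtrsim1$. The other requirements of \alg{DEFLATE} follow from Lemma \ref{lem:basis} and Theorem \ref{thm:circle}(b). With probability $1-O(n^{-2})$ in total, we therefore have $\|U_i-U_i^0\|\lesssim\delta$, where $U_1^0$ and $U_2^0$ are orthonormal bases for the spans of the eigenvectors belonging to the inside and the outside of the circle. By Theorem \ref{thm:circle}(a), the algorithm does not abort.

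Assumption \ref{assump} provides $W_i^0$ with orthonormal columns such that $\|W_i-W_i^0\|\lesssim\uu$ and
$$\|(I-W_i^0(W_i^0)^H)BU_i^0\|\lesssim\delta.$$
We have $AU_i^0=BU_i^0X_i$ with $\|X_i\|\le\|B^{-1}A\|\le M^2$, so the same bound holds with $A$ in place of $B$. The $i$th subproblem is thus an $\eta'$-restriction of $(A,B)$ via $U_i^0$, for some $\eta'\lesssim\delta$.

\medskip\noindent\textbf{2. The two subproblems account for every eigenvalue once.}
By Lemma \ref{lem:restrict}, the eigenvalues of the $i$th subproblem are at distance $\lesssim\delta$ from distinct eigenvalues of $(A,B)$. Let $(\lambda',y)$ be one of its eigenpairs, with $\|y\|=1$. Write $B^{-1}A=V\Lambda V^{-1}$, with $V$ as in Lemma \ref{lem:basis}, and write $U_i^0y=Vx$. Then $\|x\|\ge1/\sqrt m$, and $x$ is supported on the eigenvalues from side $i$ of the circle. Moreover,
$$\|BV(\Lambda-\lambda'I)x\|=\|(A-\lambda'B)U_i^0y\|\lesssim\delta .$$
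So $\lambda'$ is at distance $\lesssim\delta$ from an eigenvalue on side $i$. Since $m_i$ is the number of those eigenvalues, the spectra of the two subproblems together match $\Lambda(A,B)$ bijectively, with error $\lesssim\delta$.

\medskip\noindent\textbf{3. Errors add through the recursion.}
Fix one number $\eta=M^C\delta$ that bounds the input error and the errors in Steps 1 and 2. The constant $C$ is the same for every $M$-separated pencil. If all splits above a subproblem at depth $k<n$ have succeeded, then it is a $(k+1)\eta$-restriction of $(\widetilde A,\widetilde B)$. We may assume that $n\eta\le K_0^{-4}$. By Lemma \ref{lem:restrict} the subproblem is then $4nK_0$-separated, and hence $M$-separated, so Steps 1 and 2 apply to it. There are at most $n-1$ splits, each using fresh randomness. All of them succeed with probability $1-O(1/n)$.

\medskip\noindent\textbf{4. The outputs are accurate.}
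Composing the matchings of Step 2 gives $|D_{jj}-\lambda_j|\lesssim\delta$. The $j$th leaf $(a,b)$ is an $n\eta$-restriction of $(\widetilde A,\widetilde B)$ via a unit vector $t_j^0$, namely the product of the matrices $U_i^0$ along its path. Since $D_{jj}$ is the rounded value of $a/b$, we get $\|(\widetilde A-D_{jj}\widetilde B)t_j^0\|\lesssim\delta$. As long as all computed columns have norm at most two, each product $U_iT_i$ increases the error in a column by at most $2\eta+4\sqrt n\,\mu(n)\uu$. By induction the norms do stay below two, and $\|t_j-t_j^0\|\lesssim\delta$. The remaining two bounds follow.
\end{proof}

\section{Randomized Pencil Diagonalization}\label{sec:RPD}

\subsection{Diagonalization Routine}
As in \cite{DDS}, the left factor is recovered from the right eigenvectors with one multiplication.

\begin{algorithm}[h]
\caption{Randomized Pencil Diagonalization (\alg{RPD})\\
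\textbf{Input:} $A,B\in\C^{n\times n}$ and $\varepsilon\in(0,1)$.\\
\textbf{Requires:} $\|A\|,\|B\|\le1$ and $\uu\le\delta^5$.\\
\textbf{Output:} Matrices $S,T$ and a diagonal matrix $D$.}
\begin{algorithmic}[1]
\State Draw independent Ginibre matrices $G_1,G_2$, and set $(\widetilde A,\widetilde B)=(A+\frac\varepsilon{16}G_1,\ B+\frac\varepsilon{16}G_2)$
\State $[T,D]=\alg{EIG}(\widetilde A,\widetilde B)$
\State \Return $S=\widetilde BT$, $T$, and $D$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:RPD}
With probability $1-O(1/n)$, the matrices $S$ and $T$ computed by \alg{RPD} are invertible, and $\|A-SDT^{-1}\|\le\varepsilon$ and $\|B-ST^{-1}\|\le\varepsilon$.
\end{thm}
\begin{proof}
Let $(\widetilde A,\widetilde B)$ denote the exact perturbed pencil, and assume \eqref{eq:event}. The stored pencil differs from it by $\lesssim\uu$, so we may also assume the conclusions of Theorem \ref{thm:EIG}. Write $\widetilde B^{-1}\widetilde A=V\Lambda V^{-1}$, where $V$ has unit columns in the order given by that theorem. By Lemma \ref{lem:basis}, the vector $x_j=V^{-1}t_j$ satisfies
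$$\|x_j\|\ge\frac1{2\sqrt n},\qquad\|(\Lambda-D_{jj}I)x_j\|=\|V^{-1}\widetilde B^{-1}(\widetilde A-D_{jj}\widetilde B)t_j\|\lesssim\delta .$$
For $i\ne j$ we have $|\lambda_i-D_{jj}|\ge1/(2K_0)$, so entry $i$ of $x_j$ is $\lesssim\delta$. Thus $V^{-1}T$ is at distance $\lesssim\delta$ from a diagonal matrix whose diagonal entries have modulus at least $1/(4\sqrt n)$. It follows that $T$ is invertible, with $\|T^{-1}\|\lesssim1$.

Theorem \ref{thm:EIG} and Assumption \ref{assump} give $\|\widetilde AT-SD\|\lesssim\delta$ and $\|\widetilde BT-S\|\lesssim\uu$. Multiplying by $T^{-1}$, we obtain
\begin{equation}\label{eq:final}
\|\widetilde A-SDT^{-1}\|\lesssim\delta,\qquad\|\widetilde B-ST^{-1}\|\lesssim\delta .
\end{equation}
Since $\smin(\widetilde B)\ge1/K_0$, the matrix $S$ is invertible. For large $C_*$ both errors in \eqref{eq:final} are below $\varepsilon/2$, and \eqref{eq:event} completes the proof.
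\end{proof}

\subsection{Asymptotic Complexity and Schur Form}

\begin{prop}\label{prop:cost}
Every run of \alg{RPD} takes $O((\TMM(n)+n^2L)\log L)$ operations.
\end{prop}
\begin{proof}
By Theorems \ref{thm:circle} and \ref{thm:deflate}, a subproblem of size $m$ costs $O(m^\omega\log L+m^2(L\ell+\ell^4))$, apart from its recursive calls. The test on $m_1$ and $m_2$ in \alg{EIG} ensures that $m_1^a+m_2^a\le(1-\frac1{4000})m^a$ for every $a\ge2$. Summing level by level, the total of $m^a$ over all subproblems is at most $4000n^a$. The overall cost is therefore
$$O\big(\TMM(n)\log L+n^2(L\ell+\ell^4)\big).$$
If $L\le n^{(\omega-2)/4}$, then $L\ell+\ell^4=O(L^4)=O(n^{\omega-2})$. Otherwise $\log n=O(\log L)$, so $\ell=O(\log L)$ and $L\ell+\ell^4=O(L\log L)$.
\end{proof}

All of the routines use only products, QR factorizations, and scalar arithmetic, and $\log_2(1/\delta^5)=O(L)$. This completes the proof of Theorem \ref{thm:main}.

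\begin{cor}\label{cor:schur}
Let $\|A\|,\|B\|\le1$. Each of the following can be computed without inversion, with the operation count, precision, and success probability of Theorem \ref{thm:main}.
\begin{enumerate}
\item Upper triangular $T_A,T_B$, and $Q,Z$ within $\varepsilon$ of unitary matrices, such that $\|A-QT_AZ^H\|\le\varepsilon$ and $\|B-QT_BZ^H\|\le\varepsilon$.
\item Invertible $T$ and diagonal $D$ such that $\|A-TDT^{-1}\|\le\varepsilon$.
\item Upper triangular $T_A$, and $Z$ within $\varepsilon$ of a unitary matrix, such that $\|A-ZT_AZ^H\|\le\varepsilon$.
\end{enumerate}
\end{cor}
\begin{proof}
Run \alg{RPD} and compute QR factorizations $T\approx ZR_T$ and $S\approx QR_S$. Then $\|R_T^{-1}\|\lesssim1$. By \eqref{eq:final}, the computed matrices $Q^H\widetilde AZ$ and $Q^H\widetilde BZ$ are at distance $\lesssim\delta$ from the upper triangular matrices $R_SDR_T^{-1}$ and $R_SR_T^{-1}$. Taking their upper triangular parts gives the first item.

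For the other two, run \alg{RPD} on $(A,I)$ with accuracy $\varepsilon'=\varepsilon/(10n)$. With $X=ST^{-1}$ we have $TDT^{-1}-A=X^{-1}(SDT^{-1}-XA)$, which has norm at most $2\varepsilon'/(1-\varepsilon')\le3\varepsilon'$. The computed matrix $Z^HAZ$ is then within $4\varepsilon'$ of $R_TDR_T^{-1}$. Its strictly lower triangular part has Frobenius norm at most $4\sqrt n\,\varepsilon'<\varepsilon/2$, and can be discarded.
\end{proof}

\section{Conclusion}
Any matrix pencil can be diagonalized to backward error $\varepsilon$, without inversion and at logarithmic precision, for the price of $O(\log\log\frac n\varepsilon)$ matrix multiplications and a nearly quadratic term. This lowers the operation count of \cite{DDS}. It also provides the end-to-end floating-point guarantee asked for there, although for a different algorithm. Three questions remain.
\begin{itemize}
\item \textbf{Very High Accuracy:} The term $n^2L\log L$ arises because \alg{CIRCLE} gains one bit of the center per pass. Can it be removed at logarithmic precision?
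\item \textbf{Constant Overhead:} Do $O(\TMM(n))$ operations suffice, at logarithmic precision, for inverse polynomial $\varepsilon$? Both the band reduction and the first phase of squaring currently cost a factor of $\log L$.
\item \textbf{Practical Constants:} We have made no attempt to minimize $C_*$, and we report no experiments. It would be useful to know how small the constant in the precision can be made.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{Simons} N.~Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394, 2026.
\bibitem{BDG} Z.~Bai, J.~Demmel, and M.~Gu. An inverse free parallel spectral divide and conquer algorithm for nonsymmetric eigenproblems. \emph{Numer. Math.} 76, 1997.
\bibitem{BDD} G.~Ballard, J.~Demmel, and I.~Dumitriu. Minimizing communication for eigenproblems and the singular value decomposition. arXiv:1011.3077, 2010.
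\bibitem{BGKS} J.~Banks, J.~Garza-Vargas, A.~Kulkarni, and N.~Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found. Comput. Math.} 23, 2023.
\bibitem{BLS} C.~Bischof, B.~Lang, and X.~Sun. A framework for symmetric band reduction. \emph{ACM Trans. Math. Software} 26, 2000.
\bibitem{Col2} M.~J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem. arXiv:2611.28614, 2026.
\bibitem{Col} M.~J. Colbrook. Schur decomposition with logarithmic precision in cubic time up to logarithmic factors. arXiv:2611.29923, 2026.
\bibitem{DK} K.~Dackland and B.~K{\aa}gstr\"om. Blocked algorithms and software for reduction of a regular matrix pair to generalized Schur form. \emph{ACM Trans. Math. Software} 25, 1999.
\bibitem{DDH} J.~Demmel, I.~Dumitriu, and O.~Holtz. Fast linear algebra is stable. \emph{Numer. Math.} 108, 2007.
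\bibitem{DDHK} J.~Demmel, I.~Dumitriu, O.~Holtz, and R.~Kleinberg. Fast matrix multiplication is stable. \emph{Numer. Math.} 106, 2007.
\bibitem{DDS} J.~Demmel, I.~Dumitriu, and R.~Schneider. Generalized pseudospectral shattering and inverse-free matrix pencil diagonalization. arXiv:2306.03700, 2023.
\bibitem{DDSproj} J.~Demmel, I.~Dumitriu, and R.~Schneider. Fast and inverse-free algorithms for deflating subspaces. arXiv:2310.00193, 2023.
\bibitem{DDSdef} J.~Demmel, I.~Dumitriu, and R.~Schneider. Structured divide-and-conquer for the definite generalized eigenvalue problem. arXiv:2505.21917, 2025.
\bibitem{Ede} A.~Edelman. Eigenvalues and condition numbers of random matrices. \emph{SIAM J. Matrix Anal. Appl.} 9, 1988.
\bibitem{IP} R.~Imbach and V.~Y. Pan. New practical advances in polynomial root clustering. arXiv:1911.06706, 2019.
\bibitem{Mal} A.~N. Malyshev. Parallel algorithm for solving some spectral problems of linear algebra. \emph{Linear Algebra Appl.} 188/189, 1993.
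\bibitem{NR} C.~A. Neff and J.~H. Reif. An efficient algorithm for the complex roots problem. \emph{J. Complexity} 12, 1996.
\bibitem{PC} V.~Y. Pan and Z.~Q. Chen. The complexity of the matrix eigenproblem. \emph{Proc. STOC}, 1999.
\bibitem{Sch} A.~Sch\"onhage. Unit\"are Transformationen gro{\ss}er Matrizen. \emph{Numer. Math.} 20, 1972/73.
\bibitem{Shah} R.~Shah. Fast Hermitian diagonalization with nearly optimal precision. arXiv:2408.09880, 2024.
\bibitem{Sob} A.~Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. arXiv:2410.21550, 2024.
\bibitem{VD} P.~Van Dooren. The computation of Kronecker's canonical form of a singular pencil. \emph{Linear Algebra Appl.} 27, 1979.
\end{thebibliography}

\end{document}
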